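\documentclass{amsart}
\usepackage{amsthm,amssymb}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\eps}{\epsilon}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\tr}{\operatorname{tr}}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Minimal surfaces in a mean convex handlebody]{On the number of minimal surfaces\\ in a mean convex handlebody}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be any compact mean convex $3$-manifold without closed minimal surfaces, and let $\Gamma$ be a curve in $\partial N$. We compute the signed number of embedded minimal surfaces of each topological type bounded by $\Gamma$, and also the signed number of those invariant under any finite group of isometries. The answer is an explicit finite sum over noncrossing matchings. When $N$ is a ball, it settles a question of Hoffman and White. As an application, we find an open set of smooth Jordan curves in $\RR^3$, each of which bounds embedded minimal surfaces of every positive genus.
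\end{abstract}

\maketitle
\renewcommand{\thesubsection}{\thetheorem}

\section{Introduction}

Tomi and Tromba \cite{TT} showed by degree theory that a generic Jordan curve on the boundary of a convex body in $\RR^3$ spans an odd number of embedded minimal disks. White \cite{W89} treated all topological types: counted with the sign $(-1)^{\text{index}}$, the embedded minimal surfaces diffeomorphic to $\Sigma$ add up to $1$ if $\Sigma$ is a union of disks, and to $0$ otherwise. Hoffman and White \cite{HW} obtained the same values in every mean convex riemannian $3$-ball $N$ without closed minimal surfaces. They also counted the surfaces invariant under a group $G$ of isometries, assuming that
\begin{enumerate}
\item[$(*)$] the curve bounds a $G$-invariant region of $\partial N$,
\end{enumerate}
and they left open whether $(*)$ is needed. White \cite{W26} has recently defined the degree in great generality, and Hoffman, Mart\'{\i}n and White \cite{HMW} have computed it modulo a prime for certain families of symmetric surfaces in a ball. The Morse inequalities of Marques, Montezuma and Neves \cite{MMN} allow other ambient manifolds, but do not distinguish topological types. As far as we know, the degree for a given type has not been evaluated when $N$ is not a ball.

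In this paper we remove both the hypothesis that $N$ is a ball and the hypothesis $(*)$. First, we evaluate the degree (Theorem~\ref{Main}) for every compact strictly mean convex $N$ without closed minimal surfaces, every finite $G$, every invariant curve and every topological type. The value is a finite alternating sum, read off from the way the curve crosses a system of meridian disks. Its generating function is rational (Corollary~\ref{Rational}). For orientable $N$ and trivial $G$, it is the Kauffman bracket of the curve in the double of $N$. We then deduce that $(*)$ is unnecessary, for finite and infinite groups alike (Theorem~\ref{Ball}), and we allow weakly mean convex, piecewise smooth boundaries (Theorem~\ref{Weak}). The remaining hypothesis, that there be no closed minimal surfaces, cannot be dropped (Remark~\ref{Needed}).

Outside the ball, the degree can be nonzero for infinitely many types at once. In Section~\ref{Application} we use this to produce an open set of Jordan curves in $\RR^3$, each bounding an orientable embedded minimal surface of every genus $g\ge1$. The closest result we know is that of Bernstein and Ketover \cite{BK}, who showed that a great circle in $\mathbf S^3$ bounds nonorientable embedded minimal surfaces of unbounded genus.

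To prove Theorem~\ref{Main}, we shrink $N$ through mean convex regions until a neck pinches, and we make that neck a long thin cone. There every minimal surface of bounded genus consists of nearly flat sectors, so the count factors as a product of matrices. We never compute the individual factors. They are eliminated by comparing with the count in a ball. The gluing step is in the spirit of White's bridge principle \cite{W94} and of the resolution of a crossing in \cite[\S5]{HW}. The algebra is familiar from the Temperley--Lieb category \cite{DGG,Kh,Roz}. A different relation between minimal surfaces and link polynomials, in hyperbolic $4$-space, has been conjectured by Fine \cite{Fine}.

\section{Counting minimal surfaces}\label{Counting}

Throughout, $N$ is a compact riemannian $3$-manifold, not necessarily connected or orientable, each component of which has boundary. Except in Theorem~\ref{Ball}, $G$ is a finite, possibly trivial, group of isometries of $N$. We let $\Gamma\subset\partial N$ be a smooth, closed, embedded $1$-manifold. Curves, minimal surfaces, isotopies and normal vector fields are understood to be $G$-invariant. In particular, the index $\ind M$ of a minimal surface refers to invariant normal fields that vanish on $\partial M$. We call $M$ \emph{nondegenerate} if no such field other than $0$ is a Jacobi field.

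We say that $N$ is \emph{admissible} if $\partial N$ is smooth, its mean curvature vector is nowhere zero and points inward, and $N$ contains no closed embedded minimal surface.

A \emph{type} bounded by $\Gamma$ is a compact surface $\Sigma$ without closed components, together with an identification of $\partial\Sigma$ with $\Gamma$, taken up to homeomorphisms that are the identity on $\Gamma$. Let $\MM(N,\Gamma,\Sigma)$ be the set of embedded minimal surfaces in $N$ of type $\Sigma$. We need the following compactness theorem of White.

\begin{lemma}\label{Compactness}
Let $U$ be a $3$-manifold with boundary, not necessarily compact. Suppose that metrics on $U$ converge smoothly to one for which $\partial U$ has positive mean curvature, and that curves $\Gamma_i\subset\partial U$ converge smoothly to $\Gamma$. Let $M_i$ be properly embedded surfaces with $\partial M_i=\Gamma_i$, minimal for those metrics, whose areas and total curvatures are locally uniformly bounded. Then a subsequence converges to a smooth, properly embedded minimal surface $M$ with $\partial M=\Gamma$. It meets $\partial U$ only along $\Gamma$, and does so transversely. If every component of $M$ has boundary, the convergence is smooth and has multiplicity one.
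\end{lemma}

This is \cite[Theorem~3]{W87}, whose proof is local, in the form used in the proof of \cite[Theorem~2.4]{HW}. The maximum principle keeps the interior of $M$ away from $\Gamma$.

If $N$ is admissible, the areas of the surfaces in $\MM(N,\Gamma,\Sigma)$ are bounded, and the bound is locally uniform in the metric and the curve. (See \cite{W09}, or Proposition~\ref{Morse} below.) The Gauss--Bonnet formula then bounds their total curvatures. By Lemma~\ref{Compactness}, $\MM(N,\Gamma,\Sigma)$ is compact, also in one-parameter families, and it is open among the minimal surfaces in an extension of $N$. Hence White's degree theory (\cite{W91}; we use the formulation in \cite[Theorem~6.3]{W26}) provides an integer $d(N,\Gamma,\Sigma)$ with two properties. It is constant when $\Gamma$ moves by an isotopy and $N$ is deformed through admissible manifolds. And if all surfaces in $\MM(N,\Gamma,\Sigma)$ are nondegenerate, then
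\begin{equation}\label{Signed}
 d(N,\Gamma,\Sigma)=\sum_{M\in\MM(N,\Gamma,\Sigma)}(-1)^{\ind M}.
\end{equation}
In particular, $d\ne0$ implies that $\MM(N,\Gamma,\Sigma)$ is nonempty, whether or not there are degenerate surfaces. We collect the degrees into the formal sum
\[
 Z(N,\Gamma)=\sum_\Sigma d(N,\Gamma,\Sigma)\,\Sigma .
\]

\begin{definition}\label{States}
A \emph{disk system} is a $G$-invariant finite union $\DD$ of disjoint, properly embedded disks, transverse to $\Gamma$, such that $\DD$ cuts $N$ into balls and no element of $G$ exchanges the two sides of one of the disks. We give $\DD$ an invariant coorientation.

A \emph{matching} is a $G$-invariant pairing of the points of $X=\Gamma\cap\DD$ that can be realized by disjoint arcs in $\DD$. We identify it with those arcs. A \emph{state} is a sequence $s=(a_0,\dots,a_m)$ of matchings, where $m=m(s)\ge0$ and $a_{j-1}\ne a_j$ for each $j$.

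Given a state, take $m+1$ parallel copies of $\DD$, ordered by the coorientation, and draw $a_j$ on the $j$th copy. The copies cut $N$ into balls. On the boundary of each ball, $\Gamma$ and the arcs form disjoint closed curves. Span each of these by a disk, and glue the disks along the arcs. The resulting type is denoted by $\Sigma(s)$.
\end{definition}

If $a\neq b$, then $a\cup b$ has fewer than $|X|/2$ components. Thus $\chi(\Sigma(s))\le C-m(s)$, and each type comes from only finitely many states.

\begin{theorem}\label{Main}
Every admissible $N$ has a disk system. For any disk system, and for any type $\Sigma$ bounded by $\Gamma$,
\[
 d(N,\Gamma,\Sigma)=\sum_{s\,:\,\Sigma(s)=\Sigma}(-1)^{m(s)}.
\]
\end{theorem}

The proof occupies Sections~\ref{StateSum}--\ref{Proof}. We first explain how the theorem extends the results of \cite{HW}.

\stepcounter{theorem}
\subsection{Symmetric surfaces in a ball}
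Hypothesis $(*)$ fails, for example, when $\Gamma$ is connected and some symmetry exchanges its two sides in $\partial N$. No such restriction is needed.

\begin{theorem}\label{Ball}
Let $N$ be an admissible ball, let $G$ be any group of isometries of $N$, and let $\Gamma$ be $G$-invariant. Suppose the surfaces in $\MM(N,\Gamma,\Sigma)$ are nondegenerate. Then the sum in \eqref{Signed} is $1$ if $\Sigma$ is a union of disks and $0$ if not.
\end{theorem}

\begin{proof}
If $G$ is finite, apply Theorem~\ref{Main} with $\DD=\emptyset$. There is just one state, and its type is a union of disks.

If $G$ is infinite, we may assume that it is closed, hence a compact Lie group, and that $\Gamma\neq\emptyset$. Points of $\Gamma$ have finite stabilizers, so the identity component of $G$ is a circle. A finite extension of a circle contains finite subgroups $G_1\subset G_2\subset\cdots$ with dense union. If $M$ is $G$-invariant, the eigenfields of its Jacobi operator with nonpositive eigenvalue (invariant or not) span a finite-dimensional representation of $G$. So for large $j$, its index and nullity with respect to $G_j$ agree with those with respect to $G$.

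Now let $M_j$ be any $G_j$-invariant minimal surfaces of type $\Sigma$. A subsequence converges smoothly to a $G$-invariant $M$. For some $j_0$, the surface $M$ is nondegenerate with respect to $G_{j_0}$, and therefore isolated among $G_{j_0}$-invariant minimal surfaces. Hence $M_j=M$ far out in the subsequence. It follows that the sums for $G$ and for $G_j$ coincide when $j$ is large.
\end{proof}

\stepcounter{theorem}
\subsection{Piecewise smooth boundaries}
Suppose now that $\partial N$ is piecewise smooth, with faces of nonnegative mean curvature and interior angles at most $\pi$. Following \cite{HW}, let $\MM^*$ be obtained from $\MM(N,\Gamma,\Sigma)$ by omitting the surfaces that have an unstable component lying in $\partial N$.

\begin{theorem}\label{Weak}
Suppose that such an $N$ contains no closed minimal surfaces, that the surfaces in $\MM^*$ are nondegenerate, and that no component of $\Gamma$ has smooth minimal regions of $\partial N\setminus\Gamma$ on both sides. Then $\sum_{M\in\MM^*}(-1)^{\ind M}$ has the value given in Theorem~\ref{Main} or, for a ball, in Theorem~\ref{Ball}.
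\end{theorem}

\begin{proof}
The proofs of \cite[Theorems 2.4, 2.7 and 3.2]{HW} construct a nearby admissible $N'\subset N$, a nearby curve $\Gamma'\subset\partial N'$, and an index-preserving bijection from $\MM^*$ to $\MM(N',\Gamma',\Sigma)$, whose members are nondegenerate. That construction uses neither the topology of $N$ nor $(*)$. Apply our theorems to $N'$.
\end{proof}

\begin{remark}\label{Needed}
If closed minimal surfaces are allowed, the set being counted can be infinite, even in a ball. Let $\Pi$ be a hyperbolic pair of pants with strictly convex boundary, and let $J$ be an arc of $\partial\Pi$. Embed $\Pi\times\mathbf S^1$ in a ball as a solid of revolution that meets the boundary sphere in $J\times\mathbf S^1$. Extend the product metric so that the sphere has positive mean curvature. Two points of $J$ are joined by infinitely many simple geodesic arcs in $\Pi$. Hence the two corresponding circles bound infinitely many strictly stable embedded minimal annuli. See also \cite[\S4]{W09}.
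\end{remark}

\section{The state sum}\label{StateSum}

Write $S(N,\Gamma,\DD)=\sum_s(-1)^{m(s)}\Sigma(s)$, so that Theorem~\ref{Main} asserts $Z=S$. This section is purely topological.

By a \emph{tangle} we mean a compact $1$-manifold with boundary $X$. For tangles $\tau$ and $\tau'$, let $\Delta(\tau,\tau')$ be the union of disks bounded by the closed curve $\tau\cup\tau'$. If $a$ is a matching, we multiply a type bounded by $\tau\cup a$ and a type bounded by $a\cup\tau'$ by gluing them along $a$. Then $\Delta(a,a)$ acts as an identity.

Consider the matrices, indexed by matchings, whose $(a,b)$ entry is a formal integer combination of types bounded by $a\cup b$. They form a ring, graded by $|X|/2-\chi$. The grading is nonnegative, there are finitely many types of each degree, and the only types of degree $0$ are the $\Delta(a,a)$. Thus a matrix is invertible if and only if its degree $0$ part, a diagonal integer matrix, is invertible. In particular, $\Delta=(\Delta(a,b))$ has the inverse
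\[
 \Delta^{-1}=\sum_{m\ge0}(I-\Delta)^m .
\]
The terms of this series correspond exactly to the states. So $S$ can be described as follows. Cut $N$ along $\DD$, draw $a$ on one side of $\DD$ and $b$ on the other, span the resulting curves by disks, glue in $(\Delta^{-1})_{ab}$, and sum over $a$ and $b$.

If $\DD$ is the disjoint union of invariant parts $\DD_1$ and $\DD_2$, then $\Delta=\Delta_1\otimes\Delta_2$, and so $\Delta^{-1}=\Delta_1^{-1}\otimes\Delta_2^{-1}$. We may therefore sum over the states of the two parts independently. Taking one orbit of disks at a time, we see in particular that $S$ does not depend on the coorientation.

\medskip\noindent{\bf Example 1.}
Let $N$ be a solid torus, let $G$ be trivial, and let $\Gamma$ consist of $2n$ parallel longitudes. Using one meridian disk, we find that $S$ is the trace of $\Delta\Delta^{-1}=I$. So the degree is $1$ for each of the $\frac1{n+1}\binom{2n}{n}$ noncrossing ways to join the longitudes in pairs by annuli, and it is $0$ for all other types.
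\medskip

Let $T$ be the matrix whose $(a,b)$ entry is $t$ raised to the number of components of $a\cup b$. Let $c(a,b)$ be the number of closed curves on the cut manifold when $a$ and $b$ are drawn on the two sides of $\DD$. Each gluing along a matching lowers $\chi$ by $|X|/2$, so Theorem~\ref{Main} has the following consequence.

\begin{corollary}\label{Rational}
If $N$ is admissible, then
\[
 \sum_\Sigma d(N,\Gamma,\Sigma)\,t^{\chi(\Sigma)}=\sum_{a,b}t^{c(a,b)}\,(T^{-1})_{ab},
\]
where the rational function on the right is expanded in descending powers of $t$.
\end{corollary}

\begin{remark}
For trivial $G$, the matrix $T$ is a tensor product of meander matrices \cite{DGG}, and $T^{-1}$ gives the Temperley--Lieb projection onto tangles with no through-strands. Inserting that projection along each essential sphere is how one evaluates the Kauffman bracket in $\#_g(\mathbf S^1\times\mathbf S^2)$; see \cite{HP,CM,Roz}. So for connected orientable $N$, the function in Corollary~\ref{Rational} is the bracket of $\Gamma$, framed by $\partial N$, in the double of $N$. Here a trivial loop has value $t$ and the empty link has value $1$. We will not use this identification.
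\end{remark}

\begin{proposition}\label{Independent}
The sum $S(N,\Gamma,\DD)$ does not depend on $\DD$.
\end{proposition}

\begin{proof}
Call an orbit $O$ of disks in $\DD$ \emph{removable} if one of the balls $B$ of $N\setminus\DD$ abuts $O$ along just one side of just one disk $D$. Since no element of $G$ exchanges the sides of a disk, the translates of $B$ correspond bijectively to the disks of $O$, and the ball on the other side of $D$ is not one of them. Hence $\DD\setminus O$ is a disk system.

Fix a state for $\DD\setminus O$. The curves in the disk $\partial B\setminus D$ and in its translates consist of some closed curves together with a matching $c$ on $O$. Let $\tau$ be the tangle on the other side of $O$. Then
\[
 \sum_{a,b}\Delta(c,a)\,(\Delta^{-1})_{ab}\,\Delta(b,\tau)=\Delta(c,\tau).
\]
Thus removing $O$ does not change $S$.

If $\DD_0\subsetneq\DD$ are disk systems, the extra disks divide each ball of $N\setminus\DD_0$ into a tree of balls, and a leaf gives a removable orbit. By induction, $\DD_0$ and $\DD$ have the same sum.

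Now let $\DD$ and $\DD'$ be arbitrary. By Sard's theorem, we can make them transverse by replacing $\DD$ with a nearby parallel copy. We use induction on the number of components of $\DD\cap\DD'$. If there are none, then $\DD\cup\DD'$ is a disk system containing both.

Otherwise, let $E\subset\DD'$ be the disk cut off by an innermost circle $\alpha$ of $\DD\cap\DD'$ or, if there are no circles, by an outermost arc $\alpha$. Let $D$ be the disk of $\DD$ that contains $\alpha$. Distinct translates of $E$ are disjoint, since an element taking $E$ to a neighbor across $\alpha$ would exchange the sides of $D$. For the same reason, the translates attached to $D$ all lie on one side of it.

If $\alpha$ is an arc, let $B$ be a regular neighborhood, on that side, of the union of $D$ and those translates. If $\alpha$ is a circle, its translates in $D$ enclose equal areas, so they are not nested. Each translate of $E$ then cuts off a ball from $N\setminus\DD$, by Alexander's theorem, and we include these disjoint balls in $B$.

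In both cases $B$ is a ball, and its frontier consists of $D$ and some new disks. Choose the neighborhoods invariantly, and let $\DD_1$ be the union of the translates of the new disks, made transverse to $\Gamma$. Then $\DD\cup\DD_1$ is a disk system in which the orbit of $D$ is removable. Removing it leaves a disk system that has the same sum as $\DD$ and meets $\DD'$ in fewer curves.
\end{proof}

From now on we write $S(N,\Gamma)$. It depends only on the equivariant diffeomorphism type of the pair $(N,\Gamma)$.

\section{Mean convex Morse functions}

A function $f$ is \emph{strictly $2$-convex} if the trace $\tr_PD^2f$ is positive for every tangent $2$-plane $P$. Its regular sublevel sets then have boundaries of positive mean curvature. If $M$ is minimal, then $\Delta_Mf=\tr_{TM}D^2f$. So on a compact region carrying such an $f$, there are no closed minimal surfaces, and $\area(M)\le C\operatorname{length}(\partial M)$.

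The existence of mean convex Morse functions was studied by Gromov \cite{Gromov}. We prove the equivariant statement that we need by combining a duality argument, as in Harvey--Lawson \cite{HL}, with White's argument in \cite{W09}.

\begin{proposition}\label{Morse}
An admissible $N$ carries an invariant, strictly $2$-convex Morse function $f$ that attains its maximum exactly on $\partial N$, has no critical points there, and takes distinct values on distinct critical orbits. After deforming the metric through admissible metrics, we can assume that near each critical point $p$ there are euclidean coordinates in which $f-f(p)$ is $x^2+y^2+z^2$ or $x^2+y^2-z^2/2$.
\end{proposition}

\begin{proof}
Suppose $N$ has no strictly $2$-convex function. By the Hahn--Banach theorem, there is a nonzero positive measure $V$ on the bundle of $2$-planes such that $\int\tr_PD^2u\,dV=0$ for all smooth $u$. Let $W\subset N$ be the projection of its support.

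\begin{claim}
If $u$ is strictly $2$-convex near $p\in W$, then $u|_W$ does not have a local maximum at $p$.
\end{claim}

Indeed, subtracting $\operatorname{dist}(\cdot,p)^4$ would make the maximum strict. Let $\beta$ be a smooth convex function that vanishes up to a value slightly less than $u(p)$ and is strictly increasing afterwards. Cut off $\beta\circ u$ outside a small ball about $p$; near $W$ the cutoff acts only where $\beta\circ u=0$. The resulting function has $\tr_PD^2\ge0$ over $W$, with strict inequality over $p$. This contradicts the choice of $V$ and proves the claim.

Next, a smooth compact mean curvature flow $F_t$ that is initially disjoint from $W$ remains so. For where the distance $\delta$ to $F_t$ is small and positive, it satisfies $|\partial_t\delta-\Delta\delta|\le C\delta$. At a point $p\in W$ nearest to $F_t$ we have $\Delta\delta\ge0$, since otherwise $-\delta+\Lambda(\delta-\delta(p))^2$ would violate the claim for large $\Lambda$. Thus the distance from $W$ to $F_t$ decays at most exponentially.

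It follows that the level set flow of $N$ contains $W$ for all time \cite[\S10]{Ilm}. By \cite[\S11]{W00}, a compact mean convex level set flow in a $3$-manifold that never vanishes converges to a set whose boundary is a closed embedded minimal surface. This is a contradiction.

So there is a strictly $2$-convex function $u$, which we average over $G$. If $\delta$ now denotes distance to $\partial N$, then $-\delta+\Lambda\delta^2$ is strictly $2$-convex in a thin collar for large $\Lambda$. Take the regularized maximum of this function and $\eta u-\eta'$, where $0<\eta\ll\eta'\ll1$. Since the regularized maximum is convex and nondecreasing in its arguments, the result is strictly $2$-convex. A small invariant perturbation in the interior \cite{Was} gives the required Morse function. By $2$-convexity, its critical points have index $0$ or $1$.

Finally, use normal coordinates at a critical point $p$. A $C^1$-small change of the metric makes it flat near $p$, and a $C^2$-small change of $f$ makes $f-f(p)$ a quadratic form $q_0$ near $p$. Let $q_1$ be the desired form, with the same negative eigenspace. The forms $q_\mu=(1-\mu)q_0+\mu q_1$, $0\le\mu\le1$, are all nondegenerate, strictly $2$-convex and invariant under the stabilizer of $p$. Replace $q_0$ by $q_{\mu(|x|)}(x)$, where $\mu$ is $1$ near $0$, vanishes outside a small interval, and varies very slowly as a function of $\log|x|$. This preserves strict $2$-convexity and creates no new critical points.
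\end{proof}

\section{Minimal surfaces in thin cones}\label{Cones}

The \emph{Euler genus} of a surface is the rank of its mod $2$ intersection form. For a compact surface with $c$ components and $b$ boundary circles, it equals $2c-\chi-b$. It does not increase on passing to a subsurface.

Fix an integer $k$. For formal sums of types, we write $\equiv$ for equality modulo the types of Euler genus greater than $k$. This relation is preserved by gluing.

Let $(\rho,\phi,z)$ be cylindrical coordinates in $\RR^3$, and let $K=\{\rho\le\eps z,\ z>0\}$. Let $G_0\subset O(2)$ be finite, and take $2n$ rays in $\partial K$ at a $G_0$-invariant set of angles $\phi_1,\dots,\phi_{2n}$. An invariant noncrossing matching $a$ of the rays determines a union $C_a$ of $n$ disjoint flat sectors. Their angles add up to
\begin{equation}\label{Angles}
 \Theta(a)=\eps\,\ell(a)+O(\eps^3),\qquad \ell(a)=\sum_{\{i,j\}\in a}|e^{\sqrt{-1}\phi_i}-e^{\sqrt{-1}\phi_j}|.
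\end{equation}

\begin{lemma}\label{Distinct}
After an arbitrarily small invariant change of the angles, distinct invariant matchings have distinct values of $\ell$.
\end{lemma}

\begin{proof}
If $a$ pairs $i$ with $j$, and we take $\phi_j-\phi_i\in(0,2\pi)$, then $\partial\ell(a)/\partial\phi_i=-\cos\frac12(\phi_j-\phi_i)$. This number determines $j$. So for $a\ne b$, the gradient of $\ell(a)-\ell(b)$ never vanishes. At an invariant configuration the gradient is invariant, hence tangent to the manifold of invariant configurations. Thus the zero set is nowhere dense in that manifold.
\end{proof}

We assume from now on that the angles have this property. A properly embedded invariant minimal surface will be called \emph{tame} if it has finite total curvature and Euler genus at most $k$, and if its area in the ball of radius $R$ about a vertex is $O(R^2)$ as $R\to0$ and (when the ambient region is unbounded) as $R\to\infty$.

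We will repeatedly use one observation:
\begin{enumerate}
\item[$(\dagger)$] For small $\eps$, a set $\{\rho\le\eps|z|+C\}$ supports no nonzero stationary $2$-varifold with quadratic area growth.
\end{enumerate}
Indeed, a tangent cone at infinity would be nonzero, and its link would be a stationary $1$-varifold in two small spherical caps, contrary to the maximum principle. A point with $O(R^2)$ area in $B_R$ is removable for stationarity. So $(\dagger)$ rules out components without boundary, both in tame surfaces in $K$ and in their limits under uniform area bounds.

\begin{proposition}\label{Liouville}
If $\eps$ is sufficiently small, depending on $k$ and the angles, then the only tame surfaces in $K$ bounded by the rays are the cones $C_a$.
\end{proposition}

\begin{proof}
Let $M$ be such a surface. Since $\partial M$ consists of rays, the monotonicity formula has no boundary term. By Lemma~\ref{Compactness} and $(\dagger)$, dilates of $M$ converge smoothly, along sequences of scales tending to $0$ and to $\infty$, to cones bounded by the rays. Their links are disjoint geodesic arcs, so these cones are $C_a$ and $C_b$ for some matchings $a$ and $b$. Let $w=|x^\perp|/|x|^2$. Monotonicity gives
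\begin{equation}\label{Mono}
 2\int_Mw^2=\Theta(b)-\Theta(a).
\end{equation}
The part of $M$ between a small and a large sphere (in those sequences) has $4n$ right-angled corners and at most $n$ boundary circles. Its Euler characteristic $\chi$ is therefore at least $-k-n$. By the Gauss--Bonnet formula,
\begin{equation}\label{GB}
 \int_M|A|^2=4\pi(n-\chi)+2(\Theta(b)-\Theta(a))\le4\pi(2n+k)+4\int_Mw^2 ,
\end{equation}
where $A$ is the second fundamental form.

On a minimal surface, $\Delta\rho^2=2(2-|\nabla z|^2)\ge2$. So if $u$ is a compactly supported Lipschitz function vanishing on $\partial M$, then
\[
 2\int u^2\le-\int\nabla(u^2)\cdot\nabla\rho^2\le4\eps\int|u|\,|x|\,|\nabla u|.
\]
In terms of $L^2$ norms, $\|u\|\le2\eps\,\|\,|x|\nabla u\|$. Now $w$ vanishes on the rays, and $|x||\nabla w|\le|A|+2w$. Since $w\in L^2$, we can cut it off on dyadic annuli near $0$ and $\infty$ to get
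\[
 \|w\|\le2\eps\,(\|A\|+2\|w\|).
\]
Together with \eqref{GB}, this gives $\|w\|^2\le C(2n+k)\eps^2$ for $\eps\le1/16$, where $C$ is an absolute constant. By \eqref{Angles} and \eqref{Mono}, $\ell(b)-\ell(a)=O(\eps)$. For small $\eps$ this forces $a=b$. Then $w\equiv0$ by \eqref{Mono}, so $M=C_a$.
\end{proof}

\stepcounter{theorem}
\subsection{Inner and outer pieces}
Consider finitely many copies of $\RR^3$, permuted by $G$ through linear isometries that preserve the $z$-axes. In each copy take the double cone $\{\rho\le\eps|z|\}$, and choose rays on all the half-cones in an invariant way. We assume that Lemma~\ref{Distinct} and Proposition~\ref{Liouville} hold for each half-cone and its stabilizer, and that all sectors have angle less than $\pi/2$. A matching now means an invariant choice of matchings on all the half-cones.

An \emph{outer piece} $P$ is a compact region in a riemannian $3$-manifold with an isometric $G$-action, together with a curve in $\partial P$. We require that a neighborhood of $P$ carry a strictly $2$-convex function $f$. We also require $\partial P$ to be smooth with positive mean curvature except at finitely many vertices, near which $P$ and its curve agree with the double cones and their rays. The vertices are omitted when we speak of surfaces in $P$.

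An \emph{inner piece} $Q$ is an invariant region in the copies of $\RR^3$ whose boundary is smooth with positive mean curvature, together with a curve in $\partial Q$. Outside a compact set, $Q$ and its curve must agree with the double cones and their rays.

For small $\lambda>0$, let $P\#_\lambda Q$ be the result of replacing the part of $P$ near the vertices by the corresponding part of $\lambda Q$. It is admissible, and it comes with a smooth closed curve. Surfaces in $P$, $Q$ or $P\#_\lambda Q$ are always assumed to be bounded by the given curve.

By Proposition~\ref{Liouville}, the blow-ups of a tame surface in $P$ at the vertices are cones $C_a$. There are finitely many of these, so by continuity $a$ does not depend on the sequence of scales. The same is true of the blow-downs of a tame surface in $Q$. We say that the surface is \emph{asymptotic to $C_a$}. Truncating it gives a type bounded by the union of $a$ and the curve of the piece.

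On each piece, fix a smooth invariant function $r>0$ that equals $|x|$ near the vertices or near infinity. On $P\#_\lambda Q$, use the function from $P$ on the outer part and $\lambda r(x/\lambda)$ on the inner part. All H\"older norms below are taken with respect to the metric multiplied by $r^{-2}$, which has uniformly bounded geometry.

Suppose $M'\subset P$ and $M''\subset Q$ are tame and asymptotic to the same $C_a$. Write $M'$ and $\lambda M''$ as graphs over $C_a$ where $\sqrt\lambda\le|x|\le2\sqrt\lambda$, and interpolate with a radial cutoff. This gives a surface $M'\#_\lambda M''$ in $P\#_\lambda Q$.

\begin{lemma}\label{Limits}
\begin{enumerate}
\item Let $M_i$ be tame surfaces in a piece, bounded by curves that converge smoothly and that agree outside a fixed compact set (not containing the vertices). Then a subsequence converges to a tame surface in the $C^{2,\alpha}$ norm.
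\item Let $M_i\subset P\#_{\lambda_i}Q$ be embedded minimal surfaces of Euler genus at most $k$, where $\lambda_i\to0$. After passing to a subsequence, $M_i$ is a normal graph over $M'\#_{\lambda_i}M''$ with $C^{2,\alpha}$ norm tending to $0$, for some tame $M'$ and $M''$ asymptotic to the same cone.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (2). The function $f$ bounds the areas, and the Gauss--Bonnet formula then bounds the total curvatures. Near a vertex, the curve differs from the rays only in a part of length $O(\lambda_i)$ lying in a ball of radius $O(\lambda_i)$. So the boundary term in the monotonicity formula is $O(\lambda_i^2)$, and
\[
 \area(M_i\cap B_R)\le CR^2\qquad\text{for }R\ge\lambda_i.
\]
Thus Lemma~\ref{Compactness} applies at every scale. Limits have no components without boundary: in $P$ these are excluded by $f$, and elsewhere by $(\dagger)$. After passing to a subsequence, $M_i$ converges to a tame $M'\subset P$, and $\lambda_i^{-1}M_i$ converges to a tame $M''\subset Q$.

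At any scales $R_i$ with $\lambda_i\ll R_i\ll1$, the limits are cones $C_a$ by Proposition~\ref{Liouville}. Hence for each $\eta>0$ there is a $\Lambda$ with the following property. If $i$ is large and $\Lambda\lambda_i\le R\le1/\Lambda$, then $R^{-1}M_i$ is $\eta$-close in $C^3$ to some $C_a$ on $\{1/2\le|x|\le2\}$. For small $\eta$, continuity shows that $a$ is independent of $R$. This proves (2).

The proof of (1) is the same, with only one end of the range of scales. In an inner piece, the area bounds come from applying monotonicity inward from infinity, where the area ratio is that of some $C_a$.
\end{proof}

Let $L$ be the Jacobi operator of a tame surface in a piece. In the rescaled metric, each end is asymptotic to a half-strip of width $\theta<\pi/2$, and $r^2L$ is asymptotic to the flat laplacian. The indicial roots for the Dirichlet problem are $\pm j\pi/\theta$, $j\ge1$, and none lies in $[-2,2]$. The standard theory of cylindrical ends \cite{LMc} therefore gives two facts. First, a Jacobi field $u$ with zero boundary values decays like $\min(r,1/r)^2$ if $|u|=O(r)$ or if $\int|u|^2r^{-2}<\infty$. Second, $r^2L:C^{2,\alpha}_0\to C^{0,\alpha}$ is Fredholm of index $0$, and its kernel and cokernel are both given by these decaying fields.

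We call the piece \emph{$k$-bumpy} if no tame surface in it has a nonzero decaying Jacobi field. By Lemma~\ref{Limits}(1), there are then only finitely many tame surfaces.

\begin{lemma}\label{Generic}
Any piece can be made $k$-bumpy by an arbitrarily small isotopy of its curve, supported in a compact set away from the vertices. This applies also to an admissible manifold, regarded as an outer piece without vertices.
\end{lemma}

\begin{proof}
Fix a relatively compact invariant open set, away from the vertices, that meets every component of the curve. Let $u\ne0$ be a decaying Jacobi field on a tame $M$. By unique continuation, its conormal derivative $\partial_\nu u$ is nonzero somewhere on $\partial M$ in that set. Since $M$ is transverse to the boundary of the piece, there is a vector field $Y$, supported in that set and tangent to the boundary of the piece, such that
\[
 \int_M\langle u,LY^\perp\rangle=-\int_{\partial M}\langle\partial_\nu u,Y\rangle\ne0 .
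\]
Averaging makes $Y$ invariant without changing the integrals. By Lemma~\ref{Limits}(1), there are finitely many such fields $Y_1,\dots,Y_m$ for which the $r^2LY_j^\perp$ span the cokernel on every tame $M$.

For $\xi\in\RR^m$, move the curve by the time-one flow of $\sum\xi_jY_j$. By the implicit function theorem and Lemma~\ref{Limits}(1), the pairs $(\xi,M)$ with $\xi$ small and $M$ tame are covered by finitely many smooth $m$-dimensional manifolds of solutions. A common regular value of their projections to $\RR^m$ gives a $k$-bumpy curve. Now apply Sard's theorem.
\end{proof}

Let $\QQ$ denote the second variation form. On a sector of angle less than $\pi/2$, we have $\int|\nabla u|^2\ge4\int u^2|x|^{-2}$ for $u$ vanishing on the edges. Therefore
\begin{equation}\label{Hardy}
 \QQ(u)\ge\int|u|^2r^{-2}
\end{equation}
whenever $u$ is supported where the surface is sufficiently close to some $C_a$. In particular, tame surfaces have finite index, equal to the number of negative eigenvalues of $\QQ$ relative to $\int|u|^2r^{-2}$. For a $k$-bumpy piece $P$, inner or outer, define
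\[
 Z(P)_a=\sum(-1)^{\ind M}\,(\text{type of }M),
\]
the sum being over the tame surfaces asymptotic to $C_a$.

\begin{theorem}\label{Gluing}
If $P$ and $Q$ are $k$-bumpy and $\lambda$ is small, then
\[
 Z(P\#_\lambda Q)\equiv\sum_aZ(P)_a\,Z(Q)_a .
\]
\end{theorem}

\begin{proof}
Let $M'\subset P$ and $M''\subset Q$ be tame and asymptotic to the same cone, and let $M_\lambda=M'\#_\lambda M''$. Let $\mathcal H(u)$ be $r^2$ times the mean curvature of the normal graph of $u\in C^{2,\alpha}_0$ over $M_\lambda$. Then $\mathcal H(0)\to0$ in $C^{0,\alpha}$ as $\lambda\to0$, and $D\mathcal H$ is uniformly Lipschitz near $0$.

\begin{claim}
The inverse of $D\mathcal H(0)$ exists and is bounded independently of $\lambda$, for small $\lambda$.
\end{claim}

The operator has Fredholm index $0$. So if the claim fails, there are $\lambda_i\to0$ and fields $u_i$ of norm $1$ with $D\mathcal H(0)u_i\to0$. By the Schauder estimates, $|u_i|/r$ is bounded below at some points $p_i$. Rescale by $1/r(p_i)$ and pass to a limit. We obtain a nonzero Jacobi field with zero boundary values and $|u|=O(r)$, defined on $M'$, on $M''$, or on a full sector. The first two cases contradict $k$-bumpiness. In the third, $u$ is harmonic, and its Fourier modes are combinations of $|x|^{\pm j\pi/\theta}$. No nonzero such combination is $O(|x|)$ both at $0$ and at $\infty$. This proves the claim.

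By the inverse function theorem, $\mathcal H$ has exactly one zero in a ball of fixed radius, and the norm of that zero tends to $0$ with $\lambda$. Its graph $M$ is a nondegenerate minimal surface. In the rescaled metric, $M_\lambda$ is uniformly embedded and uniformly transverse to the boundary, so $M$ is embedded and lies in $P\#_\lambda Q$. Its type is the product of the types of $M'$ and $M''$. Distinct pairs $(M',M'')$ give distinct surfaces. By Lemma~\ref{Limits}(2), every surface of Euler genus at most $k$ arises in this way when $\lambda$ is small.

It remains to show that $\ind M=\ind M'+\ind M''$. Compactly supported test fields give the inequality $\ge$. Conversely, let $u$ be an eigenfield of $\QQ$ on $M$ with nonpositive eigenvalue, normalized by $\int|u|^2r^{-2}=1$. For large $\Lambda$, let $\zeta$ be a logarithmic cutoff that is supported in $\{\Lambda\lambda\le|x|\le\Lambda^{-1}\}$ and equals $1$ on $\{\Lambda^2\lambda\le|x|\le\Lambda^{-2}\}$. By \eqref{Hardy},
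\[
 \int\zeta^2|u|^2r^{-2}\le\QQ(\zeta u)\le\int|\nabla\zeta|^2|u|^2\le\frac C{(\log\Lambda)^2}.
\]
So no mass is lost in the necks as $\lambda\to0$. The eigenvalues are bounded below, since $r|A|$ is bounded. Hence orthonormal families of such eigenfields subconverge to orthonormal families of eigenfields on the disjoint union of $M'$ and $M''$, with nonpositive eigenvalues. By $k$-bumpiness those eigenvalues are negative. This gives the inequality $\le$.
\end{proof}

\section{Proof of the main theorem}\label{Proof}

We begin with round balls. The shrinking argument below is that of \cite{W89,HW}. The first case in the proof is the one that $(*)$ excludes.

\begin{lemma}\label{Round}
If $N$ is a disjoint union of round euclidean balls, then $Z(N,\Gamma)$ is the union of disks bounded by $\Gamma$, with coefficient $1$.
\end{lemma}

\begin{proof}
Passing to stabilizers, we may assume that $N$ is a single ball. We use induction on the number of components of $\Gamma$, the empty curve being trivial.

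Suppose that $\Gamma$ is connected and that some element of $G$ exchanges its two sides. Then $\Gamma$ bisects the area of $\partial N$. By Gage's theorem \cite{Gage}, curve shortening takes it through embedded curves to a great circle, and the flow preserves the symmetries. A great circle bounds only the flat disk, which is strictly stable.

In every other case, $\partial N\setminus\Gamma$ has a disk component $\Omega$ whose distinct translates have disjoint closures. By the Riemann mapping theorem, the action of the stabilizer of $\Omega$ on $\Omega$ is conjugate to a linear one. So we can isotope $\partial\Omega$ and its translates to tiny round circles centered at the points of an orbit $O$, while fixing the remainder $\Gamma'$ of $\Gamma$. Given $k$, we may assume that $\Gamma'$ is $k$-bumpy.

Let the radii tend to $0$, and let $M_i$ be minimal surfaces bounded by the resulting curves. Their areas are bounded. Any varifold limit is stationary away from $\Gamma'$, so it lies in the convex hull of $\Gamma'$, which misses $O$. By monotonicity, $M_i$ eventually misses fixed small spheres about the points of $O$. Therefore $M_i$ is the union of the flat disks spanning the tiny circles and a minimal surface bounded by $\Gamma'$. Conversely, any such union is embedded, and the flat disks do not contribute to the index or the nullity. The lemma follows by induction, since $k$ is arbitrary.
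\end{proof}

We will also use regions of revolution $\{\rho^2\le h(z)\}$. If $h''<2$, then $\rho^2-h(z)$ is strictly $2$-convex. If in addition the zeros of $h$ are simple, the region has smooth boundary with positive mean curvature. Suppose a component of it lies over an interval $[z_1,z_2]$ with $h(z_1)=h(z_2)=0$. Interpolating linearly between $h$ and $(z-z_1)(z_2-z)$ deforms that component to a round ball through admissible regions. Thus Lemma~\ref{Round} applies to such components too.

\begin{proof}[Proof of Theorem~\ref{Main}]
Normalize the metric and the function $f$ as in Proposition~\ref{Morse}. We show, for each regular value $c$, that $N_c=\{f\le c\}$ has a disk system and that $Z(N_c,\Gamma)=S(N_c,\Gamma)$ for every curve $\Gamma\subset\partial N_c$. By Proposition~\ref{Independent}, this assertion is unaffected by isotopies through admissible regions. So it suffices to pass a critical value, which we take to be $0$. Let $N^\pm=N_{\pm\delta}$ with $\delta$ small, and assume the assertion for $N^-$.

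If the critical points have index $0$, then $N^+$ is isotopic to the disjoint union of $N^-$ and some round balls. Both $Z$ and $S$ are multiplicative under disjoint unions, so Lemma~\ref{Round} applies. Suppose therefore that the critical points have index $1$.

\smallskip\noindent{\bf Step 1: Changing the shape of the necks.}
About each critical point, take a cylinder $\{\rho\le z_0,\ |z|\le z_0\}$ in which $f=\rho^2-z^2/2$. Call an even function $h$ on $[-z_0,z_0]$ a \emph{profile} if $h=z^2/2$ near the endpoints, $h'>0$ for $z>0$, and $h''<2$. Let $N(h)$ be the region that equals $\{\rho^2\le h(z)\}$ in the cylinders and $N_0$ elsewhere. It is admissible if $h(0)\ne0$.

Let $\zeta(z)$ be an even cutoff equal to $1$ near $0$, and set $\zeta=0$ outside the cylinders. For small $\delta$, the admissible regions
\[
 \{f\le\pm\delta(\mu+(1-\mu)\zeta)\},\qquad0\le\mu\le1,
\]
join $N^\pm$ to $N(z^2/2\pm\delta\zeta)$. The profiles with $h(0)>0$ form a convex set, as do those with $h(0)<0$. Hence $N(h)$ is isotopic through admissible regions to $N^+$ if $h(0)>0$, and to $N^-$ if $h(0)<0$.

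\smallskip\noindent{\bf Step 2: The pieces.}
Let $\Gamma\subset\partial N^+$. Choose a small $z_1>0$ such that the disks $\{|z|=z_1\}$ in the necks are transverse to $\Gamma$, and let $\DD_1$ be their union. No element of $G$ exchanges the sides of one of these disks. They divide $\Gamma$ into an outer tangle $\tau$ and an inner tangle $\tau'$. If some disk meets $\Gamma$ in an odd number of points, then $\Gamma$ bounds no surface and there are no states. So we assume that all these numbers are even. After an isotopy, $\Gamma$ crosses $\partial\DD_1$ along curves of constant $\phi$, at angles that satisfy Lemma~\ref{Distinct}.

Now fix $k$, and then choose $\eps$ as in Section~\ref{Cones}. We form four kinds of pieces, all having the same rays.
\begin{enumerate}
\item[$P$:] The outer piece $N(h_0)$, where $h_0$ is a profile equal to $\eps^2z^2$ near $0$. Its curve is $\tau$, continued at constant $\phi$ to the vertices.
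\item[$Q$:] The inner piece $\{\rho^2\le\eps^2z^2+\psi(z)\}$, whose curve is a copy of $\tau'$. Here $\psi\geq 0$ is an even bump function that is a positive constant near $0$. We take it so small in $C^2$ that $\eps^2z^2\pm\psi$ have positive derivative for $z>0$ and second derivative less than $2$.
\item[$Q_b$:] The inner piece $\{\rho^2\le\eps^2z^2-\psi(z)\}$, in which each half-cone has a rounded tip. Its curve joins the rays across the tips according to the matching $b$.
\item[$P_c$:] The outer piece $\{\rho^2\le h_1(z),\ |z|\le1\}$ in the copies of $\RR^3$. Here $h_1$ is even, equals $\eps^2z^2$ near $0$, is positive on $(0,1)$, has a simple zero at $1$, and satisfies $h_1''<2$. Its curve joins the rays across the far ends according to the matching $c$.
\end{enumerate}
By Lemma~\ref{Generic}, we may assume that each of these finitely many pieces is $k$-bumpy.

\smallskip\noindent{\bf Step 3: Eliminating the unknown factors.}
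Define a row vector $u$, a column vector $v$, and matrices $B$ and $C$ by
\[
 u_a=Z(P)_a,\quad v_a=Z(Q)_a,\quad B_{ca}=Z(P_c)_a,\quad C_{ab}=Z(Q_b)_a .
\]
The regions $P\#_\lambda Q$ and $P\#_\lambda Q_b$ are $N(h)$ for the profiles $h=h_0\pm\lambda^2\psi(z/\lambda)$. By Step~1, they are isotopic to $N^+$ and $N^-$. The regions $P_c\#_\lambda Q_b$ and $P_c\#_\lambda Q$ are unions of balls of revolution, to which Lemma~\ref{Round} applies. So Theorem~\ref{Gluing} gives
\begin{align*}
 uv&\equiv Z(N^+,\Gamma), & (uC)_b&\equiv Z(N^-,\tau\cup b),\\
 BC&\equiv\Delta, & (Bv)_c&\equiv\Delta(c,\tau').
\end{align*}
The degree $0$ parts of $B$ and $C$ are diagonal integer matrices whose product is $I$. Hence $B$ and $C$ are invertible, and $BC\equiv\Delta$ implies $C\Delta^{-1}B\equiv I$. Therefore
\[
 Z(N^+,\Gamma)\equiv(uC)\,\Delta^{-1}(Bv)\equiv\sum_{b,c}Z(N^-,\tau\cup b)\,(\Delta^{-1})_{bc}\,\Delta(c,\tau').
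\]
The two outer expressions do not depend on $k$, so they are equal.

\smallskip\noindent{\bf Step 4: Identifying the state sum.}
Cutting $N^+$ along $\DD_1$ gives a copy of $N^-$ and one ball for each neck. In $N^-$, the disks of $\DD_1$ correspond to caps centered at the tips. Take a disk system $\DD_2$ for $N^-$. A nearby parallel copy of it misses the tips, and a rotationally symmetric isotopy then pushes it off the caps. We may also assume that it is transverse to $\tau$. Then $\DD_1\cup\DD_2$ is a disk system for $N^+$.

By the inductive hypothesis, $Z(N^-,\tau\cup b)=S(N^-,\tau\cup b,\DD_2)$. Since we may sum over the states of $\DD_1$ and $\DD_2$ independently, the last expression in Step~3 is $S(N^+,\Gamma,\DD_1\cup\DD_2)$. Proposition~\ref{Independent} completes the proof.
\end{proof}

\section{Curves that bound minimal surfaces of every genus}\label{Application}

In this section $G$ is trivial.

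\begin{proposition}\label{Product}
Let $F$ be a compact connected surface with boundary. Suppose that $N$ is admissible and is diffeomorphic to $F\times[0,1]$ with its corners rounded. Let $\Gamma=\partial F\times\{\frac13,\frac23\}$. Then
\[
 \sum_\Sigma d(N,\Gamma,\Sigma)\,t^{\chi(\Sigma)}=1+(t^2-1)^{\chi(F)}.
\]
\end{proposition}

\begin{proof}
Cut $F$ along $E\ge1$ disjoint arcs into $V$ disks, so that $\chi(F)=V-E$. The products of the arcs with $[0,1]$ form a disk system. Each of its disks meets $\Gamma$ in four points and has two matchings, which we call horizontal and vertical. In that order, the matrix for one disk is
\[
 T=\begin{pmatrix}t^2&t\\t&t^2\end{pmatrix},\qquad T^{-1}=\frac1{t(t^2-1)}\begin{pmatrix}t&-1\\-1&t\end{pmatrix}.
\]
If $j$ of the $m$ cut faces of a ball carry the vertical matching, then there are $j$ curves on that ball when $j\ge1$, and two when $j=0$. So in Corollary~\ref{Rational} the ball contributes the tensor
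\[
 v^{\otimes m}+(t^2-1)\,w^{\otimes m},\qquad v=(1,t),\quad w=(1,0).
\]
We have $v\cdot T^{-1}v=1$, $\,v\cdot T^{-1}w=0$, and $w\cdot T^{-1}w=(t^2-1)^{-1}$. Since $F$ is connected, the only nonzero terms are the one with $v$ at every ball and the one with $w$ at every ball. They are $1$ and $(t^2-1)^{V-E}$.
\end{proof}

For instance, if $\chi(F)=-m<0$, then for every $j\ge0$ the signed number of surfaces with Euler characteristic $-2m-2j$ is $\binom{m+j-1}{j}$.

\begin{theorem}\label{EveryGenus}
Let $N$ be an admissible orientable handlebody of genus $3$. There is a Jordan curve $\Gamma\subset\partial N$ such that $d(N,\Gamma,\Sigma)=1$ for the orientable type $\Sigma$ of each genus $g\ge1$. Consequently, every smooth curve isotopic to $\Gamma$ in $\partial N$ bounds an embedded orientable minimal surface of every positive genus.
\end{theorem}

\begin{proof}
Let $F$ be a torus with one open disk removed. The curve $\partial F\times\{\frac13,\frac23\}$ bounds an annulus in the boundary of $F\times[0,1]$. Attach a $1$-handle to $F\times[0,1]$ with one foot on each side of that annulus, and identify the result with $N$. Join the two boundary circles of the annulus by a band in $\partial N$ that runs once over the handle. The union of the annulus and the band is bounded by a single curve $\Gamma$.

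The cocore of the handle meets $\Gamma$ in two points, so its matrix $T$ is $(t)$. Cutting along it recovers the curve of Proposition~\ref{Product}. The state sum computed there therefore gives
\[
 \sum_\Sigma d(N,\Gamma,\Sigma)\,t^{\chi(\Sigma)}=\frac1t\Big(1+\frac1{t^2-1}\Big)=\sum_{g\ge1}t^{1-2g}.
\]
Any embedded minimal surface bounded by $\Gamma$ is connected. Together with the annulus and the band, it forms a closed embedded surface in $N$. Since $N$ embeds in $\RR^3$, that surface is orientable. So the coefficient of $t^{1-2g}$ is the degree for the orientable type of genus $g$.
\end{proof}

\begin{corollary}
There is a nonempty open set of smooth Jordan curves in $\RR^3$, each of which bounds an embedded orientable minimal surface of every genus $g\ge1$. In particular, there are real analytic Jordan curves with this property.
\end{corollary}

\begin{proof}
By Lawson and Michelsohn \cite{LM}, $\RR^3$ contains a handlebody $N$ of genus $3$ whose boundary has positive mean curvature. It is admissible, because $\RR^3$ contains no closed minimal surfaces. Let $\Gamma$ be as in Theorem~\ref{EveryGenus}. Any curve sufficiently near $\Gamma$ in the smooth topology is the image of $\Gamma$ under a diffeomorphism of $\RR^3$ near the identity. The image of $N$ is still admissible, so the theorem applies to it. Real analytic curves are dense among smooth ones.
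\end{proof}

\end{document}
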